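# Infinitely many embedded hypersurfaces of every constant mean curvature in generic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Σ be a closed embedded nondegenerate minimal hypersurface, of any dimension n ≥ 2 and any Morse index. For every c > 0 and every large N we construct an embedded doubling of Σ with N necks and mean curvature c. Consequently, for an open dense set of metrics on any closed manifold of dimension 3 to 7, every c > 0 is the mean curvature of infinitely many closed connected embedded hypersurfaces. This proves a strong form of Zhou's twin bubble conjecture for generic metrics. The constant c may be replaced by any positive function.

## 1. Introduction

How many closed hypersurfaces of a given constant mean curvature c > 0 does a closed manifold $M^{n+1}$ contain? For $3\le n+1\le7$, the best results known to us are the following.

- Zhou and Zhu [ZZ] found one almost embedded example for each c. Bellettini and Workman [BW] obtained an embedded one when the Ricci curvature is positive.
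- For large c, Pacard and Xu [PX] found at least cat(M) examples. For small c, Dey [D] found at least a constant times $c^{-1/(n+1)}$.
- Pacard and Sun [PS] and Mazurowski [M] doubled certain minimal hypersurfaces for sufficiently small c. Mazurowski's construction requires index 0 or 1 and a local foliation by constant mean curvature hypersurfaces.
- For generic metrics, Mazurowski and Zhou [MZ] proved an alternative. Either there are infinitely many almost embedded examples, or there are infinitely many with mean curvature less than c that enclose half the volume.

Zhou's *twin bubble conjecture* [Z] asks for two examples for every c. It is listed as open in [GM] and [T]. Gaspar and Marx-Kuo [GM] conjecture that every function h is the mean curvature of infinitely many hypersurfaces. They prove this for certain h that vanish along a strictly stable minimal hypersurface, which excludes positive constants.

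We take $H=\operatorname{div}\nu$, where ν is the outward normal.

**Theorem A.** *Let $n\ge2$, and let Σ be a closed connected embedded minimal hypersurface in a smooth Riemannian manifold $(M^{n+1},g)$. Let $h\in C^\infty(M)$ be positive on Σ. Assume that Σ has no nonzero Jacobi field or, more generally, that every Jacobi field is the normal part of a Killing field preserving h.*

*Then for every large N there is a compact domain whose boundary $S_N$ is smooth, connected and embedded, and satisfies $H=h$. The hypersurface $S_N$ is the boundary of a thin neighbourhood of Σ with N catenoidal necks inserted, and $S_N\to2\Sigma$ as varifolds.*

**Corollary B.** *Let M be closed, with $3\le\dim M\le7$. There is an open dense set of smooth metrics on M, containing all bumpy metrics, with the following property. For every $c>0$ there are infinitely many closed connected embedded hypersurfaces of constant mean curvature c, with bounded area and unbounded first Betti number. The same holds for every smooth positive prescribed mean curvature.*

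The set of metrics does not depend on c. Theorem A also applies, for every c > 0, to round spheres, flat tori and products $\Sigma\times\mathbb R$. We do not settle the twin bubble conjecture for arbitrary degenerate metrics.

**Method.** We keep the mean curvature fixed and use the spacing of the necks as the small parameter. The local picture is that of doubly periodic constant mean curvature surfaces near a double plane (see Ritoré [R]). For any reasonably distributed set of N points, a convex problem determines the neck sizes. We then solve $H=h$ up to one force on each neck. The forces form the gradient of a function of the positions, which we maximize. The main issue is to show that at a maximum the necks neither collide nor leave large holes.

Building doublings from singular solutions of a linear equation is the approach of Kapouleas and Kapouleas–McGrath [KM]. Chu and Stern [CS] used a Coulomb energy to place the necks of minimal doublings of index one surfaces. Lemma 1 is a screening estimate in the spirit of [CM]. The last step of Section 7 adapts Lieb's separation argument for Coulomb systems (see [RS]).

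## 2. Conventions

Until Section 8, Σ is two-sided and its Jacobi operator $J=\Delta+V_\Sigma$ is invertible. In Fermi coordinates $(x,t)$ we have $g=g_t+dt^2$. The symbols Δ, ∇ and d refer to $(\Sigma,g_0)$. Near $p\in\Sigma$ we use normal coordinates y, with $r=|y|$ and flat Laplacian $\Delta_0$.

Put
$$\ell=N^{-1/n},\qquad \tau=\ell^{n/(n-1)},\qquad\theta=\tau/\ell,\qquad a=\begin{cases}\tau|\log\ell|,&n=2,\\ \tau,&n\ge3.\end{cases}$$
The necks will have spacing about ℓ and radius about τ, and the sheets will have height about a. We constantly use
$$\tau^{n-1}=\ell^n,\qquad\theta^{n-1}=\ell,\qquad \ell\le\sqrt\tau\le\theta,\qquad \ell^2=o(a),\qquad a=o(\ell).$$

Fix a small δ and a large K, to be chosen in Section 7. A configuration $P\in\Sigma^N$ is *admissible* if its points are more than $\delta\ell/4$ apart and $d(x,P)<10K\ell$ for all $x\in\Sigma$. Set $r_0=\delta\ell/100$. Let $\chi\ge0$ be a cutoff equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. For $p\in P$ put $\chi_p=\chi(r/r_0)$.

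Throughout, N is large and estimates are uniform over admissible P. Constants in $\lesssim$, $\asymp$ and O may depend on δ and K.

We also fix a small Hölder exponent ε. We write $A\preceq B$, or $A=\tilde O(B)$, if $|A|\lesssim\ell^{-C\varepsilon}B$ with C depending only on n. For example, $a\preceq\tau$. Only finitely many such C occur, so we can choose ε so that $\tilde O(\theta^{1/10})=o(1)$ throughout.

## 3. The model problem

Let Γ be the fundamental solution of $-\Delta_0$. Thus $\Gamma=-\frac1{2\pi}\log r$ if $n=2$, and Γ vanishes at infinity if $n\ge3$. The catenoid of waist radius σ is $|t|=k_\sigma(r)$, where
$$k_\sigma(r)=\sigma\int_1^{r/\sigma}\frac{ds}{\sqrt{s^{2n-2}-1}}=b(\sigma)-q(\sigma)\Gamma(r)+\sigma e(r/\sigma).\tag{1}$$
Here $q(\sigma)=|S^{n-1}|\sigma^{n-1}$ and $e^{(j)}(s)=O(s^{4-3n-j})$ as $s\to\infty$. If $n=2$ then $b(\sigma)=\sigma\log(2/\sigma)$. Otherwise $b(\sigma)$ is a positive multiple of σ.

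Let κ be a fixed smooth radial probability density, rescaled to have support in $B_{r_0}\subset\mathbb R^n$. For $x\in\Sigma$ define the density $\kappa_x$ by
$$\langle v\rangle_x=\int_\Sigma\kappa_xv=\int\kappa(y)\,v(\exp_xy)\,dy.$$
Put $\Gamma_\kappa=\Gamma*\kappa$, $I=\int\kappa\Gamma_\kappa$ and $m=\int(\Gamma-\Gamma_\kappa)=O(\ell^2)$. The radial function $\Gamma-\Gamma_\kappa$ is nonnegative and supported in $B_{r_0}$, and
$$\int\kappa v-v(0)=\int(\Gamma-\Gamma_\kappa)\Delta_0v.\tag{2}$$

Let $s(\sigma)=b(\sigma)-q(\sigma)I$. As $N\to\infty$, the function $z\mapsto s(z\tau)/a$ converges in $C^1_{loc}(0,\infty)$ to a positive multiple of z. For $n=2$ the limit is z. The relation
$$q(\sigma)=\ell^nQ(s(\sigma)/a)$$
therefore defines Q on any fixed interval $[\Lambda^{-1},\Lambda]$, and $Q(z)\to c_nz^{n-1}$ in $C^1$ there, with $c_n>0$. Extend Q smoothly to ℝ with $Q'\asymp1$. Let Φ be a primitive of $\ell^nQ(\cdot/a)$, and define
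$$W(P)=\min_u\Big\{\int_\Sigma\big(\tfrac12|\nabla u|^2-hu\big)+\sum_{p\in P}\Phi\big(\langle u\rangle_p+mh(p)\big)\Big\}.$$
The functional is coercive with positive definite second variation. So its minimizer u is unique and depends smoothly on P. It satisfies
$$-\Delta u=h-\sum q_p\kappa_p,\qquad q_p=\ell^nQ(s_p/a),\qquad s_p=\langle u\rangle_p+mh(p).\tag{3}$$
In particular $\sum q_p=\int_\Sigma h$.

**Lemma 1.** *If $\alpha_p\asymp\ell^n/a$, the solution of $-\Delta v+\sum\alpha_p\langle v\rangle_p\kappa_p=f$ satisfies*
$$\|v\|_\infty+\sqrt a\,\|\nabla v\|_\infty\lesssim a\|f\|_\infty.$$

*Proof.* The operator is positive definite, so v exists. Suppose that along a sequence $N\to\infty$ we have $\max v=\|v\|_\infty=1$ and $a\|f\|_\infty\to0$. Rescale lengths by $a^{-1/2}$ about a maximum point. The rescaled Laplacians are bounded, so a subsequence converges in $C^1_{loc}(\mathbb R^n)$.

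Since $\ell=o(\sqrt a)$ and P is admissible, the bounded functions $a\sum\alpha_p\kappa_p$ have a weak limit ϱ with positive infimum. The limit of v solves $\Delta_0v=\varrho v$ and has a positive maximum. This is impossible.

Thus $\|v\|_\infty\lesssim a\|f\|_\infty$, and hence $|\Delta v|\lesssim\|f\|_\infty$. The interior gradient estimate on balls of radius $\sqrt a$ finishes the proof. ∎

**Lemma 2.** *For a suitable Λ, there are radii $\sigma_p\asymp\tau$ with $q_p=q(\sigma_p)$ and $s_p=s(\sigma_p)$. Moreover,*
$$u\asymp a,\qquad|\nabla u|\lesssim\sqrt a,\qquad|\nabla^ju|\preceq\ell^{2-j}\quad(j\ge2).$$
*Put $\beta_p=\nabla u(p)$, and $u_p=u+q_p\Gamma_\kappa$ on $B(p,4r_0)$. Then*
$$\Delta_0u_p=-h+\tilde O(\tau),\qquad u_p(0)=b(\sigma_p)+\tilde O(\ell^2\tau),\tag{4}$$
$$\nabla_pW=q_p\beta_p+O(\ell^{n+2}).\tag{5}$$

*Proof.* We can write $q_p=\alpha_p\langle u\rangle_p+O(\ell^n)$ with $\alpha_p\asymp\ell^n/a$. Lemma 1 gives $|u|\lesssim a$ and $|\nabla u|\lesssim\sqrt a$.

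Rescale $u/a$ as before about a maximum or a minimum point. Any limit solves $-\Delta_0v=h(x_0)-\varrho\,Q_\infty(v)$, where $Q_\infty$ is a limit of Q. Here $0<\varrho_-\le\varrho\le\varrho_+$, with bounds independent of Λ. Hence $Q_\infty(v)\le\max h/\varrho_-$ at a maximum, and $Q_\infty(v)\ge\min h/\varrho_+$ at a minimum. For large Λ, the values of $u/a$ therefore lie in a compact subinterval of $(\Lambda^{-1},\Lambda)$. This gives the $\sigma_p$. Global Schauder estimates applied to (3) give the higher derivative bounds.

Next,
$$\Delta_0u_p+h=q_p(\kappa_p-\kappa)+(\Delta_0-\Delta)u=\tilde O(\ell^2+\ell\sqrt\tau)=\tilde O(\tau),$$
and each derivative costs a factor $\ell^{-1}$. In particular $|\nabla\Delta_0u_p|\lesssim1$. By (2) and radial symmetry,
$$u_p(0)=\langle u\rangle_p+q_pI+mh(p)+\tilde O(\ell^2\tau),$$
which proves (4).

Since u is a minimizer, $\nabla_pW=q_p\big(\nabla_x\langle u\rangle_x|_{x=p}+m\nabla h(p)\big)$. In normal coordinates,
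$$\nabla_x\langle u\rangle_x|_{x=p}=\int\kappa\,\partial u+O(\ell^2)=\int\kappa\,\partial u_p+O(\ell^2).$$
By (2) this is $\beta_p+O(\ell^2)$, which proves (5). ∎

## 4. The approximate solution

We use the weights
$$\rho=\min\{d(x,P),\ell\},\qquad\omega=(\ell/\rho)^{n-\varepsilon}.$$
On our hypersurfaces $\rho\gtrsim\tau$. Hence
$$\omega\ge1,\qquad\rho\omega\lesssim\tau/\rho\lesssim1.$$
The norm $\|T\|_\omega$ is the supremum of $\omega^{-1}(|T|+\rho^\varepsilon[T]_\varepsilon)$, with the Hölder seminorm taken on intrinsic balls of radius $\rho/10$. Pointwise estimates in Sections 4 and 5 include the same bound for $\rho^\varepsilon[T]_\varepsilon$. Unless another variable is named, *even* and *odd* refer to $t\mapsto-t$.

### The necks

Let $C_p$ be the Euclidean catenoid of radius $\sigma_p$ in the coordinates $(y,t)$ at p. Its normal $\nu=(\nu',\nu_t)$ points out of $\{|t|<k_{\sigma_p}\}$, so that
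$$\nu'=-(\sigma_p/r)^{n-1}y/r.$$
Its linearized mean curvature operator is $\mathcal L_p=-\Delta_{C_p}-|A|^2$. Its *core* is the part where $r<2\sigma_p$.

By scaling a fixed $O(n)\times\mathbb Z_2$-equivariant field, choose a field **n** along $C_p$ with $\mathbf n\cdot\nu=1$, and with $\mathbf n=\partial_t/\nu_t$ for $r\ge3\sigma_p/2$.

Fix a constant $R_0$ larger than all the ratios $2\sigma_p/\tau$. Define the vector-valued function, independent of t,
$$\psi_p=\tau^{-2}\chi\big(r/(R_0\tau)\big)\,y.$$
Then $\|\psi_p\|_\omega\preceq1$, and
$$\int_{C_p}\psi_p\otimes\nu'=-\mu_p\,\mathrm{Id},\qquad\mu_p\asymp\ell^n.$$

There is an even function $\xi_p$ on $C_p$, lying in the first spherical harmonic and linear in $\beta_p$, such that
$$\mathcal L_p\xi_p=\lambda_p^0\cdot\psi_p,\qquad\int_{C_p}\xi_p\psi_p=0,\qquad\lambda_p^0=-2q_p\beta_p/\mu_p,\tag{6}$$
$$\xi_p=(\beta_p\cdot y)|\nu_t|-(|t|+B_p)\,\beta_p\cdot\nu'\quad\text{for }r\ge2R_0\tau,\tag{7}$$
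where $B_p=O(\tau)$ is a constant.

To see this, solve the ordinary differential equation in (6) evenly, starting from the waist. On the upper end, the solution is a combination of the rotation and translation Jacobi fields that appear in (7). Apply Green's identity against $\nu'$. A rotation coefficient β contributes $q_p\beta$ at each end, so $2q_p\beta=-\mu_p\lambda_p^0$ and $\beta=\beta_p$. Adding a multiple of $\beta_p\cdot\nu'$ gives the orthogonality.

### The hypersurface

Let $v_p=u_p-u_p(0)-\beta_p\cdot y$ and $\zeta_p=1-\chi(r/2\sigma_p)$. Over $B(p,r_0)$, define S by displacing $C_p$ by
$$Y_p^0=\xi_p\mathbf n+\zeta_pv_p\operatorname{sgn}(t)\,\partial_t.$$
For $r\ge4\sigma_p$ this produces the graphs of $\pm U_p$, where $U_p=k_{\sigma_p}+\xi_p/|\nu_t|+v_p$. By (1), (4) and (7),
$$U_p-u=\tilde O(\ell^4+\ell^2\tau+\tau^{3/2}\ell)=\tilde O(\ell^2\sqrt\tau\,\theta)\quad\text{for }r_0\le r\le4r_0.\tag{8}$$
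Each derivative costs a factor $\ell^{-1}$. Complete S by the graphs of $\pm U$, where $U=u+\sum\chi_p(U_p-u)$.

Over $B(p,4r_0)$ we identify S with the corresponding part of $C_p$. The two position vectors F and $F_0$ satisfy
$$|t|\preceq\tau,\quad |D^2F_0|\preceq\omega,\quad|D(F-F_0)|\preceq\sqrt\tau,\quad|D^2(F-F_0)|\preceq\sqrt\tau\,\omega+1.\tag{9}$$
On the graphical part, $|U|\preceq\tau$, $|\nabla U|\preceq\rho\omega+\sqrt\tau$ and $|\nabla^2U|\preceq\omega$.

For $4\sigma_p\le r\le r_0$ we have $|U-k_{\sigma_p}|\lesssim\sqrt a\,r$, while concavity gives $k_{\sigma_p}\gtrsim ar/\ell$. Thus $U=(1+o(1))k_{\sigma_p}$ there. Farther out, $U\asymp a$. So S is embedded and bounds a thin domain Ω. Its sheets are $\gtrsim\tau$ apart outside the cores, and every point is within $O(\ell)$ of a neck. Therefore
$$\text{intrinsic distance on }S\ \lesssim\ \theta^{-1}\cdot\text{extrinsic distance}.\tag{10}$$

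We use two standard expressions for the mean curvature. For an immersion F,
$$H=\mathfrak a(F,DF)D^2F+\mathfrak b(F,DF).\tag{11}$$
The coefficients have uniformly bounded derivatives while DF is close to an isometry, and $\mathfrak a$ depends on F only through $g(F)$. For a graph $t=U(x)$ with upward normal,
$$H=-\big(g_U^{ij}+O(|\nabla U|^2)\big)\nabla_{ij}U-V_\Sigma U+O(U^2+|\nabla U|^2).\tag{12}$$
Both remainders are smooth functions of $(x,U,\nabla U)$.

Define
$$f_0=H_S-h-\sum\lambda^0_p\cdot\psi_p,\qquad \mathcal C_p(\Omega)=\tau^{-n}\int_\Omega\psi_p,\qquad\Pi_pf=\mu_p^{-1}\int_{C_p}\chi_pf\,\nu'.$$
The functional $\Pi_p$ annihilates functions that are odd in t or even in y. Direct integration gives
$$|\Pi_pf|\lesssim\|f\|_\omega,\qquad|\Pi_pf|\lesssim\ell\sup|f|.\tag{13}$$

**Lemma 3.** *We have $\|f_0\|_\omega\preceq\sqrt\tau\,\theta$, $|\mathcal C_p(\Omega)|\preceq\tau$ and $|\Pi_pf_0|\preceq\tau\theta^{1/10}$.*

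*Proof.* Outside the balls $B(p,r_0)$, equations (3), (8) and (12) give $f_0=\tilde O(\sqrt\tau\theta)$.

Suppose next that $4R_0\tau\le r\le r_0$. Replacing g by the Euclidean metric changes H by
$$O\big((|U|+r^2)|\partial^2U|+r|\partial U|+|\partial U|^2+|U|\big)=\tilde O(\tau\omega).$$
The Euclidean operator is $H_0(U)=-\Delta_0U+T(\partial U)\partial^2U$, where T vanishes to second order at 0. We have $H_0(k_{\sigma_p})=0$, and the linearization at $k_{\sigma_p}$ annihilates $\xi_p/|\nu_t|$ in this region. Also $|\partial^jv_p|\preceq r^{2-j}$. Taylor's formula gives
$$|H_0(U)+\Delta_0v_p|\preceq(\rho\omega)^2+\tau\omega+(\rho\omega+\sqrt\tau)\sqrt\tau(\sqrt\tau\omega+1)\preceq\tau\omega.$$
By (4), $f_0=\tilde O(\tau\omega)$ here.

Finally consider $r\le R\tau$, where $4R_0\le R\le\theta^{-1/10}$, and rescale lengths by $\tau^{-1}$. The following expansions hold in $C^3$ on unit balls.

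- The metric is $g_{\rm Eucl}+\tau t\,\dot g+\tilde O(\tau^2R^2)$, where $\dot g=\partial_tg_t(p)|_{t=0}$.
- The prescribed curvature h becomes $\tau h(p)+\tilde O(\tau^2R)$.
- The displacement is $Y_1+Y_2+\tilde O(\tau\theta R^3)$. Here $Y_1=\tilde O(\sqrt\tau R)$ comes from $\xi_p$, and $Y_2=\tilde O(\tau R^2)$ comes from the quadratic Taylor polynomial of $v_p$.

Expand $\tau f_0$. The terms linear in $\beta_p$ cancel by (6). Up to an error $\tilde O(\tau\theta R^4)$, the remaining terms are quadratic in $\beta_p$, or linear in one of $\tau t\dot g$, $\tau h(p)$ and $Y_2$. All of them are $\tilde O(\tau R^4)$ and are even in y.

Taking $R=4R_0$ completes the first estimate. The same expansion and the orthogonality in (6) give the second.

For the third, take $R=\theta^{-1/10}$. The regions $r\le R\tau$, $R\tau\le r\le r_0$ and $r\ge r_0$ contribute to $\Pi_pf_0$ at most $\tilde O(\tau\theta R^5)$, $\tilde O(\tau R^{1-n})$ and $\tilde O(\ell\sqrt\tau\theta)$ respectively. Each is $\tilde O(\tau\theta^{1/10})$. ∎

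## 5. The linearized problem

Consider vector fields $Y=(Y',Y^t)$ along S that are vertical outside the cores, with norm
$$\|Y\|_*=\sup|Y^t|+\tau^{-1}\sup|Y'|+\sup|DY|+\|D^2Y\|_\omega.$$
This norm allows a neck to move vertically by much more than its radius.

Let $\mathcal X$ be the space of such fields that, on each core, have the form $w\mathbf n+t_p\partial_t$ with $t_p$ constant and $\int_{\rm core}w\nu_t=0$. Taking normal components identifies $\mathcal X$ with $C^{2,\varepsilon}(S)$.

Let $S_Y$ be obtained by adding Y in coordinates. For $\lambda=(\lambda_p)$ put $|\lambda|=\max|\lambda_p|$. We work on the ball
$$\|Y\|_*+|\lambda|\le\tau^{1/4}\theta.\tag{14}$$
By (10), $S_Y$ is then embedded and bounds a thin domain $\Omega_Y$. Define
$$\mathcal F(Y,\lambda)=\Big(\big[H-h-\textstyle\sum(\lambda_p^0+\lambda_p)\cdot\psi_p\big]_{S_Y},\ \big(\mathcal C_p(\Omega_Y)\big)_p\Big).$$
The target has the norm $\|(f,c)\|=\|f\|_\omega+\max|c_p|$. On the ball (14),
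$$\|D^2\mathcal F\|\preceq1.\tag{15}$$
For $H-h$ this follows from (11), which is affine in the second derivatives. For the terms involving $\psi_p$, subtract a vertical translation from Y on the support of $\psi_p$ and rescale by $\tau^{-1}$. Both the translation and the $C^1$ norm of the rescaled remainder are $O(\|Y\|_*)$. The terms depend smoothly on these data, with uniform bounds.

**Proposition 4.** *The operator $D\mathcal F(0)$ is invertible, with $\|D\mathcal F(0)^{-1}\|\preceq1$. The $\lambda_p$-component of $D\mathcal F(0)^{-1}(f,c)$ equals*
$$\Pi_pf+\tilde O\big(\sqrt\tau\,\|(f,c)\|\big).$$

*Proof.* We construct an approximate right inverse. Assume $\|(f,c)\|\le1$. Write LX for the first component of the linearization in the direction $(X,0)$, whether or not $X\in\mathcal X$.

*Comparison with the catenoid.* Differentiate (11) and use (9). For $\|X\|_*\preceq1$ we get, over $B(p,4r_0)$,
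$$LX=\mathcal L_p(X\cdot\nu)+X^t\Theta_p+\tilde O(\sqrt\tau\,\omega+1).\tag{16}$$
Here $\Theta_p=\partial_t\mathfrak a(0,DF_0)D^2F_0=\tilde O(\omega)$ is the variation of the mean curvature of $C_p$ under the constant metric variation $\dot g$. It is even in both t and y. The variation of $\lambda_p^0\cdot\psi_p$ is included in the error $\sqrt\tau\omega$. The error 1 comes only from terms $\tilde O(1)X$ and $\tilde O(1)DX$.

Call X *small* if $|X|\preceq\tau$, $|DX|\preceq\sqrt\tau+\rho\omega$ and $|D^2X|\preceq\omega$. For small X the last two terms, and also $X^t\Theta_p$, are $\tilde O(\sqrt\tau\omega)$. Using (12) as well, we obtain for small X
$$\begin{aligned}LX&=\mathcal L_p(X\cdot\nu)+\tilde O(\sqrt\tau\,\omega)&&\text{over }B(p,4r_0),\\ LX&=\mp\Delta X^t+\tilde O(\sqrt\tau)&&\text{on the sheets }\pm U\text{ where }\rho\ge r_0,\\ D\mathcal C_p(X)&=\tau^{-n}\textstyle\int_{C_p}\psi_p\,X\cdot\nu+\tilde O(\sqrt\tau).\end{aligned}\tag{17}$$

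*Step 1: the necks.* We use the Fredholm theorem for asymptotically Euclidean ends ([LM]; see [MP] for Hölder spaces). Let $C^{k,\varepsilon}_\gamma$ be the scale-invariant Hölder space of functions of growth $r^\gamma$ on $C_p$. For noninteger γ, the operator $\mathcal L_p:C^{2,\varepsilon}_\gamma\to C^{0,\varepsilon}_{\gamma-2}$ is Fredholm. Its range is the annihilator of the Jacobi fields that are $O(r^{2-n-\gamma})$.

Take $\gamma=2-n+\varepsilon$. Separation of variables shows that the decaying Jacobi fields are spanned by the components of $\nu'$:

- In mode 0 the solutions come from vertical translation (odd) and dilation (even), and neither decays.
- In mode 1 the second solution comes from a rotation, and it grows.
- In a higher mode, divide a decaying solution by the positive mode 1 solution $r^{1-n}$. The quotient tends to zero at both ends, so it vanishes by the maximum principle.

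With $\lambda_p=\Pi_pf$, the function $\chi_pf+\lambda_p\cdot\psi_p$ is orthogonal to $\nu'$. After scaling, we can therefore solve
$$\mathcal L_pw_p-\lambda_p\cdot\psi_p=\chi_pf,\qquad\tau^{-n}\int_{C_p}\psi_pw_p=c_p,$$
with $|D^jw_p|\preceq\rho^{2-j}\omega$ for $j\le2$ and $r\le4r_0$. The second equation is arranged by adding $\tilde O(\tau)\cdot\nu'$. We choose the solution linearly in the data, and even when f is even.

The field $X_1=\sum\chi_pw_p\mathbf n$ is small. By (17), up to an error of norm $\tilde O(\sqrt\tau)$, it remains to solve for
$$f_1=f-\sum\big(\mathcal L_p(\chi_pw_p)-\lambda_p\cdot\psi_p\big).$$
This function is $\tilde O(1)$ and vanishes over every $B(p,r_0)$. On the two sheets write $f_1=f_e\pm f_o$, where $f_e$ and $f_o$ are functions on Σ.

*Step 2: the even part.* We vary the neck radii. Solve
$$-\Delta v+\sum\dot q_p\kappa_p=f_e,\qquad\dot q_p=q'(\sigma_p)\dot\sigma_p,\qquad\dot\sigma_p=\langle v\rangle_p/s'(\sigma_p).$$
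Lemma 1 and Schauder estimates give $|v|+|\dot\sigma_p|\preceq\tau$, $|\nabla v|\preceq\sqrt\tau$ and $\|v\|_{C^{2,\varepsilon}}\preceq1$.

Put $\hat v_p=v+\dot q_p\Gamma_\kappa$. As in (4),
$$\Delta_0\hat v_p=\tilde O(\tau)\ \text{ on }B(p,r_0),\qquad\hat v_p(0)=b'(\sigma_p)\dot\sigma_p+\tilde O(\ell^2\tau).$$
Near p define
$$X_2=\frac{\dot\sigma_p}{\sigma_p}(F_0\cdot\nu)\,\mathbf n+\zeta_p\big(\hat v_p-\hat v_p(0)\big)\operatorname{sgn}(t)\,\partial_t.$$
Differentiating (1) in σ shows that $X_2=\pm(v+\tilde O(\ell^2\tau))\partial_t$ for $r_0\le r\le2r_0$. Each derivative of the error costs $\ell^{-1}$. Use $\chi_p$ to patch $X_2$ to $\pm v\partial_t$. The resulting field is small.

The first summand of $X_2$ gives the dilation Jacobi field, which is orthogonal to $\psi_p$. The second is $\tilde O(\sqrt\tau\,r)$. On its normal component, $\mathcal L_p$ gives $\tilde O(\sqrt\tau/\tau)$ where $r\le4\sigma_p$. On the rest of $B(p,r_0)$, the linearization of $H_0$ gives
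$$\tilde O\big(\tau+(\rho\omega)^2+\sqrt\tau\rho\omega^2\big).$$
Both bounds are $\tilde O(\sqrt\tau\omega)$. By (17),
$$LX_2=f_e+\tilde O(\sqrt\tau\,\omega),\qquad D\mathcal C_p(X_2)=\tilde O(\sqrt\tau).$$

*Step 3: the odd part.* We move the two sheets together. Solve $-J\varphi=f_o$, so that $\|\varphi\|_{C^{2,\varepsilon}}\preceq1$. Put
$$X_3=\varphi\,\partial_t-\sum\chi_p\,t\,(\nabla\varphi(p)\cdot\nu')\,\mathbf n.$$
Then $\|X_3\|_*\preceq1$. The sum is a small field whose second derivatives are $\tilde O(\tau\omega/\rho)$.

Near p, the function $X_3\cdot\nu$ is the sum of a translation Jacobi field, a rotation Jacobi field, and a remainder whose j-th derivatives are $\tilde O(\rho^{2-j})$. So (16) gives
$$LX_3=\varphi(p)\Theta_p+\tilde O(\sqrt\tau\,\omega+1)\quad\text{over }B(p,4r_0).\tag{18}$$
Where $\rho\ge4R_0\tau$, linearize (12) instead, and use $|\nabla U|\preceq\tau/\rho$. On the two sheets,
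$$LX_3=\pm f_o-\varphi\big(\partial_tg^{ij}_t|_{t=0}\nabla_{ij}U+\partial_th|_{t=0}\big)+\tilde O(\tau\omega/\rho).\tag{19}$$
The middle term is even.

Use (19) for $\rho\ge\theta^{1/2}\ell$. Use (18) for $\rho\le\theta^{1/2}\ell$, where $f_o=0$ and $1\le\theta^{1/2}\omega$. Together they show that the odd part of $LX_3$ is $\pm f_o+\tilde O(\theta^{1/2}\omega)$. Its even part $f'$ satisfies $\|f'\|_\omega\preceq1$. By (13) and (18), $|\Pi_pf'|\preceq\sqrt\tau$.

Also $D\mathcal C_p(X_3)=\tilde O(\sqrt\tau)$. Indeed, a vertical translation contributes $\tilde O(\tau)$, since minimality of Σ gives $\partial_t\det g_t=O(|t|)$. On the support of $\psi_p$, the field $X_3-\varphi(p)\partial_t$ is small and has odd normal component, so (17) applies.

*Step 4: conclusion.* Apply Steps 1 and 2 to $(-f',0)$. Since $f'$ is even, no new odd part arises. The multipliers change by $\tilde O(\sqrt\tau)$.

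On each core, the sum of all our fields has the form $w\mathbf n+\varphi\partial_t$ with $w=\tilde O(\tau)$. To put it in $\mathcal X$, add $(t_p-\varphi)(\partial_t-\nu_t\mathbf n)$ for the appropriate constant $t_p=\varphi(p)+\tilde O(\tau)$. This field is small, supported in the core, and tangent to $C_p$. By (17) it causes an error of norm $\tilde O(\sqrt\tau)$.

We have built a linear map $\mathcal R$, with $\|\mathcal R\|\preceq1$ and $\lambda_p$-component $\Pi_pf+\tilde O(\sqrt\tau)$, such that
$$D\mathcal F(0)\mathcal R=\mathrm{Id}+\mathcal E,\qquad\|\mathcal E\|\preceq\theta^{1/2},\qquad\|\Pi_p\mathcal E\|\preceq\sqrt\tau.$$
The last bound holds because the only error larger than $\tilde O(\sqrt\tau)$ is odd.

Thus $\mathcal R(\mathrm{Id}+\mathcal E)^{-1}$ is a right inverse. Its multipliers are as claimed, because $(\mathrm{Id}+\mathcal E)^{-1}=\mathrm{Id}-\mathcal E(\mathrm{Id}+\mathcal E)^{-1}$.

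Finally, up to finite rank terms, $D\mathcal F(0)$ is a scalar second order elliptic operator on S, with nN extra unknowns and nN extra equations. It has index zero, so it is invertible. ∎

## 6. Reduction to the positions

**Proposition 5.** *There are a smooth function E on the admissible configurations, and embedded perturbations $S_P$ of the hypersurfaces S, such that $S_P$ has mean curvature h whenever P is a critical point of E. Moreover,*
$$|\nabla_p(E-2W)|=o(\ell^na)\quad\text{for every }p\in P.\tag{20}$$

*Proof.* By Lemma 3, (15) and Proposition 4, the contraction principle gives a unique zero $(Y,\lambda)$ of $\mathcal F$ in the ball (14). It satisfies
$$\|Y\|_*+|\lambda|\preceq\sqrt\tau\,\theta,\qquad\lambda_p=-\Pi_pf_0+\tilde O(\tau\theta)=\tilde O(\tau\theta^{1/10}).\tag{21}$$
The hypersurface $S_P=S_Y$ is smooth by elliptic regularity.

For fixed N, all the data depend smoothly on P. Identify nearby hypersurfaces S by a smooth family of diffeomorphisms. The implicit function theorem and uniqueness then show that the solution depends smoothly on P. Define
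$$E(P)=\operatorname{Area}(S_Y)-\int_{\Omega_Y}h.$$

Move one point p with unit velocity e, transporting its frame in parallel. The normal coordinates of a fixed point change at the rate $-e+O(r^2)$. Let $\dot\psi_p$ be the resulting derivative of $\psi_p$, and let V be the normal velocity of $S_P$. The first variation formula and the differentiated constraints $\int_{\Omega_Y}\psi_{p'}=0$ give
$$\nabla_pE\cdot e=\sum_{p'}(\lambda^0_{p'}+\lambda_{p'})\cdot\int_{S_P}\psi_{p'}V=-(\lambda_p^0+\lambda_p)\cdot\int_{\Omega_Y}\dot\psi_p.$$

By the divergence theorem, the integral of $\partial_e\psi_p$ over the Euclidean catenoidal domain is $-\mu_pe$. The displacement $\xi_p\mathbf n$ does not change this integral to first order, because $\xi_p$ is odd in y and $\partial_e\psi_p$ is even in y. A vertical translation affects only the volume density. That effect and all remaining changes have relative size $\tilde O(\tau+\|Y\|_*)$. Hence
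$$\nabla_pE=-\mu_p\big(\mathrm{Id}+\tilde O(\sqrt\tau\,\theta)\big)(\lambda^0_p+\lambda_p).$$

At a critical point all the multipliers $\lambda_p^0+\lambda_p$ therefore vanish, and $H=h$. In general, (6) and (21) give
$$\nabla_pE=2q_p\beta_p+\tilde O(\ell^n\tau\theta^{1/10}).$$
Together with (5) and $\ell^2=o(a)$, this proves (20). ∎

## 7. Choosing the positions

In this section $C_0$ denotes constants independent of δ and K, and $C_\delta$ denotes constants independent of K. We choose first δ, then K, then N.

Take a maximal $4K\ell$-separated set $\{z_j\}\subset\Sigma$, and let $B_j$ be the closed ball of radius $K\ell$ about $z_j$. For large K there are at most $N/2$ such balls.

Let $\mathcal K$ be the set of configurations whose points are at least $\delta\ell$ apart and which meet every $B_j$. This is a compact set of admissible configurations. It is nonempty for small δ: extend $\{z_j\}$ to a maximal $\delta\ell$-separated set and discard the surplus points.

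**Let P maximize E on $\mathcal K$.** Call $p\in P$ *free* if $P\setminus\{p\}$ still meets every $B_j$. At least $N/2$ points are free, and any two non-free points are at least $2K\ell$ apart. We will show that all points are free and that all distances exceed $\delta\ell$. Each point can then be moved in every direction within $\mathcal K$, so P is a critical point of E.

### Two inequalities

Let G be the Green function of $-\Delta$ on Σ, acting also as an operator. It is bounded below. It equals $\Gamma(d)+O(1)$ if $n=2$, and $(1+o(1))\Gamma(d)$ as $d\to0$ if $n\ge3$. Put
$$I(x)=\int\kappa_xG\kappa_x,\qquad\mathcal D(x,p)=\tfrac12\int(\kappa_x-\kappa_p)\,G(\kappa_x-\kappa_p).$$
These asymptotics imply
$$|I(x)-I(p)|\le C_0\ell^{2-n},\qquad\mathcal D(x,p)\le C_\delta\ell^{2-n}\Big(1+\frac{d(x,p)}\ell\Big),\qquad q_p\mathcal D(x,p)\le(1+o(1))s_p.\tag{22}$$
For the last bound, $q_p\mathcal D=O(\ell^2)$ if $n\ge3$. If $n=2$, then $q_p\mathcal D\le(1+o(1))\sigma_p|\log\ell|$.

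Suppose p is free and $d(x,P\setminus\{p\})\ge\delta\ell$. We claim that
$$\langle u\rangle_x-\langle u\rangle_p\le q_p\mathcal D(x,p)+o(a)\,d(x,p).\tag{23}$$

Let $P'\in\mathcal K$ be obtained by moving p to x. Join p to x by a minimizing geodesic, with detours around the disjoint balls $B(p',\delta\ell/3)$ for $p'\ne p$. This path has length at most $C_0d(x,p)$, and all configurations along it are admissible. By (20) and maximality,
$$W(P')-W(P)\le o(\ell^na)\,d(x,p).$$
For a lower bound, evaluate the functional defining $W(P')$ at $u+v$. Bound each Φ-term below by its tangent line at the old value, and use (3). This gives
$$W(P')-W(P)\ge q_p\big(\langle u\rangle_x-\langle u\rangle_p+m(h(x)-h(p))\big)+\min_v\Big\{\tfrac12\int|\nabla v|^2+q_p\big(\langle v\rangle_x-\langle v\rangle_p\big)\Big\}.$$
The minimum equals $-q_p^2\mathcal D(x,p)$. Since $q_p\asymp\ell^n$ and $m=o(a)$, the claim follows.

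We also need a mean value inequality. Fix $R\ge1$, and let $G_{z,R}$ be the Dirichlet Green function of $B(z,R\ell)$ with pole z. For large N it lies within a factor 2 of $\Gamma(d(z,\cdot))-\Gamma(R\ell)$, so its integral is comparable to $R^2\ell^2$. For every smooth Ψ, Green's formula gives
$$\min_\Sigma\Psi\le\Psi(z)+\int G_{z,R}\,\Delta\Psi\le\max_\Sigma\Psi.\tag{24}$$

### Step A: the fluxes are comparable

We show that
$$q_p\le C_0\ell^n\ \text{ for all }p,\qquad q_p\ge\ell^n/C_0\ \text{ for free }p.\tag{25}$$

Let z be a maximum point of u. Since $\sum q_p=\int h$, we have $q_{\max}\ge\ell^n\int h$. The function u varies by $o(a)$ over distances $O(\ell)$. So every $p\in P\cap B(z,\ell)$ has $q_p\ge(1-o(1))q_{\max}$.

By (3) and (24),
$$\sum q_p\langle G_{z,1}\rangle_p\le C_0\ell^2.$$
Hence $B(z,\ell/2)$ contains at most $C_0$ points of P. For small δ, there is therefore a point $x\in B(z,\ell/4)$ with $d(x,P)\ge\delta\ell$.

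For each free p, (22) and (23) now give $\max u\le2s_p+o(a)$. It follows that $q_{\max}\le(2^{n-1}+o(1))q_p$. At least $N/2$ points are free and $\sum q_p=\int h$, so (25) follows.

### Step B: every point is free

Suppose that some $B_j$ contains only one point of P. Choose x within $2\ell$ of $z_j$ with $d(x,P)\ge\delta\ell$.

For each $x\in\Sigma$ we can choose a smooth function $\vartheta_x$ with
$$d(x,\cdot)^2/C_0\le\vartheta_x\le C_0\,d(x,\cdot)^2,\qquad|\Delta\vartheta_x|\le\tfrac12\min_\Sigma h.$$
Put $\Psi=u+\vartheta_x$. Then $\Delta\Psi\le-\frac12\min h+\sum q_p\kappa_p$, and $|\Delta\Psi|\le C_\delta$ by (25). If $B(z,(R+1)\ell)$ contains at most one point of P, then (24) gives
$$\Psi(z)-\min\Psi\ge\big(R^2/C_0-C_\delta(1+\log R)\big)\ell^2.\tag{26}$$

Choose $R=R(\delta)$ so that the right side is positive, and let z be a minimum point of Ψ. Then $B(z,(R+1)\ell)$ contains at least two points of P. If $K>R+1$, one of them, say p, is free.

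The function $\Psi-\min\Psi$ is nonnegative, vanishes at z, and has Laplacian bounded by $C_\delta$. The inhomogeneous Harnack inequality gives
$$\langle\Psi\rangle_p\le\min\Psi+C_\delta\ell^2.$$
With $d=d(x,p)$, inequalities (22), (23) and (25) give
$$\langle\Psi\rangle_x-\langle\Psi\rangle_p\le C_\delta(\ell^2+\ell d)-d^2/C_0\le C_\delta\ell^2.$$
So some $z'\in B(x,r_0)$ satisfies $\Psi(z')\le\min\Psi+C_\delta\ell^2$.

But (26) applies at $z'$ with $R=K/2$. This is a contradiction when K is large in terms of δ. Hence every $B_j$ contains at least two points, and every point is free. In particular, both bounds in (25) hold for all p.

### Step C: the separation is strict

Suppose that $d(p,p')=\delta\ell$ for some $p,p'\in P$. Remove the charge at p by setting
$$u^p=u+q_pG\kappa_p,\qquad\Psi=u^p-\vartheta_p.$$
Then
$$\Big|\Delta\Psi-\sum_{p''\ne p}q_{p''}\kappa_{p''}\Big|\le C_0.$$
By (24) with $R=1$ and by (25), every z within $2\delta\ell$ of $P\setminus\{p\}$ satisfies
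$$\Psi(z)\le\max\Psi-M_\delta\ell^2,\qquad M_\delta=\frac{\Gamma(3\delta)-\Gamma(1)}{C_0}-C_0.$$
Note that $M_\delta\to\infty$ as $\delta\to0$. The estimate applies on the support of $\kappa_p$, so
$$\langle\Psi\rangle_p\le\max\Psi-M_\delta\ell^2.$$

For small δ it also shows that a maximum point x of Ψ is more than $2\delta\ell$ from $P\setminus\{p\}$. Thus $|\Delta\Psi|\le C_0$ on $B(x,2r_0)$. The Harnack inequality gives $\langle\Psi\rangle_x\ge\max\Psi-C_0\ell^2$. Therefore
$$\langle\Psi\rangle_x-\langle\Psi\rangle_p\ge(M_\delta-C_0)\ell^2.\tag{27}$$

On the other hand, (23) applies to p and x. With $d=d(x,p)$, expanding $\mathcal D$ turns it into
$$\langle u^p\rangle_x-\langle u^p\rangle_p\le\tfrac12q_p\big(I(x)-I(p)\big)+o(a)\,d\le C_0\ell^2+\ell d.$$
Hence
$$\langle\Psi\rangle_x-\langle\Psi\rangle_p\le C_0\ell^2+\ell d-d^2/C_0\le C_0\ell^2.$$
This contradicts (27) once δ is small, and the required smallness does not depend on K.

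So P is a critical point of E. By Proposition 5, $S_N=S_P$ is embedded and has $H=h$. It is connected and has N necks by construction. The cores have total area $O(N\tau^n)=o(1)$. The rest consists of two graphs whose heights tend to zero uniformly, and whose slopes are bounded and tend to zero in measure. Thus $S_N\to2\Sigma$. This proves Theorem A for two-sided nondegenerate Σ.

## 8. The remaining cases

**Jacobi fields induced by Killing fields.** Let $\varphi_j$ be an $L^2$-orthonormal basis of $\ker J$, induced by Killing fields $V_j$ that preserve h. Add to $\mathcal F$ the components
$$\mathcal G_j=\int_{S_Y}t\varphi_j.$$
Add new unknowns $\gamma_j$, and subtract from the first component of $\mathcal F$ the Lagrange term
$$\sum\gamma_j\big(\partial_\nu(t\varphi_j)+t\varphi_jH\big).$$

The bound (15) persists. We have $\int_S\omega\preceq1$ and $|\nabla U|^2\preceq\tau\omega$. Hence $\mathcal G_j(S)=\tilde O(\tau)$, $D\mathcal G_j(X)=\tilde O(\tau)$ for small X, and
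$$D\mathcal G_j(X_3)=2\int_\Sigma\varphi\varphi_j+\tilde O(\tau).$$
On S, the coefficient of $\gamma_j$ is a bounded odd function plus $\tilde O(\tau\omega)$. On the sheets it equals $\pm\varphi_j+\tilde O(\tau\omega)$.

In Step 3 of Proposition 4, choose γ so that $f_o+\sum\gamma_j\varphi_j$ is orthogonal to $\ker J$. Solve $-J\varphi=f_o+\sum\gamma_j\varphi_j$, with the numbers $2\int\varphi\varphi_j$ prescribed by the new components of the data. With the Lagrange term included, (18) and (19) hold as before. So Proposition 4 holds for the enlarged system.

The new constraints do not involve P explicitly. The formula for $\nabla_pE$ and all of Section 7 are therefore unchanged. We obtain a hypersurface on which the first variation of $\operatorname{Area}-\int h$ equals $\sum\gamma_jD\mathcal G_j$. This variation vanishes on each $V_i$, whereas
$$D\mathcal G_j(V_i)=\int_{S_N}V_i(t\varphi_j)=2\delta_{ij}+o(1).$$
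Thus $\gamma=0$ and $H=h$.

**One-sided Σ.** Regard t as the fibre variable of the normal line bundle. The reflection $t\mapsto-t$ is globally defined, and so is the symmetric hypersurface S. Even functions on its sheets are functions on Σ. Odd functions are sections of the normal bundle, on which J acts. With $f_o$, φ and $\varphi_j$ read as such sections, every construction above is independent of the local trivialization. The same proof applies, and Theorem A is proved. ∎

**Proof of Corollary B.** Consider the set of metrics that admit a closed connected embedded nondegenerate minimal hypersurface. It is open by the implicit function theorem. In these dimensions every metric admits a closed embedded minimal hypersurface [P, SS], so the set contains all bumpy metrics. Bumpy metrics are dense [W].

For a metric in this set, apply Theorem A. The areas of the $S_N$ converge to $2\operatorname{Area}(\Sigma)$. Since $b_1(S_N)\ge N-1$, infinitely many of them are distinct. ∎
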